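\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\vp}{\varpi}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Fil}{\operatorname{Fil}}
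\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\head}[1]{\medskip\noindent\underline{\textit{#1}}}

\begin{document}
\title{Semistable reduction from $p$-adic to positive characteristic Non Abelian Hodge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that on a $p$-adic variety with good reduction, of any dimension, every generalized representation reduces to flat connections and Higgs bundles in characteristic $p$, however large its Higgs field is. The Sen operator reduces to the $p$-curvature, and semistable objects have semistable reductions. As a consequence, spectral data in characteristic $p$ that come from a Higgs bundle in characteristic $0$ are realized by flat connections, for every $p$ and every rank.
\end{abstract}

\section{Introduction}
Two of the known Non Abelian Hodge Theorems involve a prime $p$, and they have the same form.
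On a curve in characteristic $p$, the stack of flat connections is a twist of the stack of Higgs bundles over the Hitchin base. This is due to Groechenig \cite{Gro} and Chen-Zhu \cite{CZ}, and Fernandez Herrero-Zhang \cite{HZ} prove the semistable version for reductive groups.
Over a complete algebraically closed extension $K$ of $\mathbb{Q}_p$, Faltings \cite{Fal} and Heuer \cite{Heu} match Higgs bundles with generalized representations, also called v-bundles. On a curve, the stack of v-bundles is again a twist of the stack of Higgs bundles, by Heuer-Xu \cite{HX}.
They point out this resemblance in \cite[\S1.7]{HX} and leave the relation between the two theories open.

To pass from $K$ to its residue field $k$, one needs integral structures on v-bundles.
These are understood for objects that are small in the sense of Faltings, that is, locally trivial modulo $p^\alpha$ with $\alpha$ at least $1/(p-1)$, see \cite{Fal,AGT,AHLB}.
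Smallness confines the Hitchin image to a fixed bounded set. In this paper we treat every $\alpha>0$, and thereby all v-bundles.

Let $\fX$ be a smooth formal scheme over $\cO_K$, with generic fiber $X$ and special fiber $X_k$. An open subset of $\fX$ is \emph{big} if its complement has codimension at least $2$ in $X_k$. On a curve, the only big open subset is $\fX$.
Let $\vp\in\cO_K$ with $0<|\vp|<1$. A lattice in a v-bundle $V$ is \emph{$\vp$-small} if it is trivial modulo $\vp$ locally on $\fX$ (Definition \ref{def: small}).
Our first result determines exactly when such a lattice exists, in terms of the spectral radius $\|\theta_V\|$ of the Sen operator.

\begin{introthm}[= Theorem \ref{thm: exist}]\label{intro: exist}
A v-bundle $V$ on $X$ has a $\vp$-small lattice on a big open subset of $\fX$ if and only if
\[\|\theta_V\|\leq \ell(\vp):=\max_{n\geq 1}|\vp^n/n|.\]
\end{introthm}

Since $\ell(\vp)\to\infty$ as $|\vp|\to1$, every $V$ has such lattices.
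Let $\xi_n=\zeta_n-1$, where $\zeta_n$ is a primitive $p^n$-th root of unity. Define $m$ by $|\xi_m|\leq|\vp|<|\xi_{m+1}|$, and let $\lambda\in k$ be the class of $\xi_m/\vp$.
Let $Y_m$ be the $k$-variety whose $m$-th Frobenius twist is $X_k$.

\begin{introthm}[= Theorem \ref{thm: red}]\label{intro: red}
For $m\geq1$, there is a canonical tensor functor $\red_\vp$ from $\vp$-small lattices to flat $\lambda$-connections on $Y_m$.
The normalized Sen operator $p^m\vp^{-p^m}\theta_V$ preserves every $\vp$-small lattice, and it reduces to the $p^{m-1}$-th power of the $p$-curvature.
\end{introthm}

Thus the Hitchin morphism for v-bundles specializes to the de Rham-Hitchin morphism, up to Frobenius.
As $|\vp|$ grows, the reductions are successively flat connections on $Y_1$, Higgs bundles on $Y_1$, flat connections on $Y_2$, and so on. Neighbouring terms are related through Hodge and conjugate filtrations (Proposition \ref{prop: flow}), as in the Higgs-de Rham flows of \cite{LSZ}.

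\begin{introthm}[= Theorems \ref{thm: ss} and \ref{thm: surj}]\label{intro: ss}
Suppose that $\fX$ is projective, that $m\geq1$, and that $\|\theta_V\|\leq\ell(\vp)$.
\begin{enumerate}
\item $V$ is semistable (Definition \ref{def: ss}) if and only if it has a $\vp$-small lattice on a big open subset whose reduction is slope semistable. The Jordan-H\"older factors of this reduction depend only on $V$ and $\vp$. This applies to all continuous representations $\pi_1(X)\to\GL_r(K)$.
\item If $X$ is a curve of genus at least $2$, then every $\lambda$-connection on $Y_m$ of degree divisible by $p^m$ is the reduction of a $\vp$-small lattice.
\end{enumerate}
\end{introthm}

On such a curve, the semistable v-bundles of rank $r$ and degree $e$ are therefore exhausted by the subsets $\|\theta_V\|\leq\ell(\xi_m)$. The $m$-th subset specializes onto the semistable de Rham moduli space of $Y_m$ in rank $r$ and degree $p^me$.

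These results also give information in characteristic $p$. In higher dimension, the characteristic polynomial of a Higgs field need not be that of a $p$-curvature, already in rank one \cite{Zha}. A lift to characteristic $0$, however ramified, removes this obstruction.

\begin{introthm}[= Theorem \ref{thm: char p}]
Suppose that $\fX$ is proper. Let $(E,\phi)$ be a Higgs bundle of rank $r$ on $X$ whose characteristic polynomial extends to $\fX$. Then its reduction is the characteristic polynomial of the $p$-curvature of a flat connection on a reflexive sheaf of rank $r$ on $Y_1$.
\end{introthm}

The usual constructions for small objects exponentiate the Higgs field, and they diverge in our range. Instead, we descend to the $m$-th layer of a toric tower by a sharp form of the Tate-Sen method. There a v-bundle becomes a difference module at a root of unity.
The closest earlier work is that of Morrow-Tsuji \cite{MT}, who describe generalized representations over $A_{\inf}$ that are trivial modulo $\mu$ by $q$-connections and construct their de Rham specialization. That construction suggests the functor $\red_\vp$ when $\lambda\neq0$. It starts from a lattice over $A_{\inf}$, whereas we start from an arbitrary v-bundle.
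Twisted Weyl algebras at roots of unity are studied in a fixed coordinate by Gros-Le Stum-Quir\'os \cite{GLQ}.
In the range $m=0$, the comparison in Theorem \ref{intro: exist} is discussed in \cite[Rem. 7.20]{AHLB}.
The proof of Theorem \ref{intro: ss} adapts Langton's argument \cite{Lan}, and uses the characteristic $p$ correspondence for part (2).
We only consider the group $\GL_r$, and we assume good reduction throughout.

\subsection{Notation}
Let $\fm\subset\cO_K$ be the maximal ideal. We choose the $\zeta_n$ so that $\zeta_{n+1}^p=\zeta_n$, and we use them to trivialize Tate twists. We have $\xi_0=0$ and $|\xi_{n+1}|^{p^n}=|p|^{1/(p-1)}$.
The letters $\vp,m,\lambda$ keep the meaning given above. We have $\ell(\vp)=|\vp^{p^m}/p^m|$, and we set $\epsilon:=|\vp/\xi_{m+1}|<1$.

The formal scheme $\fX$ is connected, quasi-compact and separated, of relative dimension $d$. The variety $Y_n$ has the same underlying space as $X_k$, and its structure sheaf is $\cO_{X_k}^{1/p^n}$.
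A $\lambda$-connection satisfies $\nabla(fs)=f\nabla s+\lambda s\otimes\rd f$. Its $p$-curvature is $\psi(\partial)=\nabla_\partial^p-\lambda^{p-1}\nabla_{\partial^p}$.

By a v-bundle we mean a finite locally free $\wh\cO$-module on the pro-\'etale site of \cite{Sch}. Over an affinoid perfectoid it is given by a finite projective module \cite[Thm. 3.5.8]{KL}.
A lattice in $V$ on an open subset $U\subset\fX$ is a finite locally free $\wh\cO^+$-submodule $\cV\subset V|_{U_K}$ with $\cV[1/p]=V|_{U_K}$.

\section{Small lattices of arbitrary radius}
In \S\ref{sec: review}, we recall the results that we take from the literature.
In \S\ref{sec: descent}, we describe $\vp$-small lattices by difference modules.
We construct their reduction in \S\ref{sec: red}, and we prove their existence in \S\ref{sec: exist}.

\subsection{Review of toric towers and the Sen operator}\label{sec: review}

\head{Charts.}
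A chart is a nonempty affine open $U=\Spf R\subset\fX$ together with units $T_1,\dots,T_d$ that define an \'etale map to the torus.
Set $R_n=R[T_1^{1/p^n},\dots,T_d^{1/p^n}]$, and let $R_\infty$ be the completed union of the $R_n$.
It defines an affinoid perfectoid Galois cover $U_\infty\to U_K$ with group $\Gamma=\bigoplus_i\bZ_p\gamma_i$. Here $\gamma_i$ multiplies $T_i^{1/p^n}$ by $\zeta_n$ and fixes the roots of the other $T_j$.
The ring $R_n\otimes k$ is the ring of functions on $Y_n$ over $U$. It is a domain, so the norm with unit ball $R_n$ is multiplicative. This norm has values in $|K|$ and does not change when $U$ shrinks.
The ring $R_n$ is coherent, and a finitely generated $R_n$-module without $p$-torsion is finitely presented \cite[\S1]{BL}. Such a module is locally free wherever its reduction modulo $\fm$ is.

Put $S_i=T_i^{1/p^m}$ and $\partial_i=S_i\,\partial/\partial S_i$. The operator $\gamma_i-1$ maps $R_m$ into $\xi_mR_m$. For $m\geq1$, the operator $(\gamma_i-1)/\xi_m$ reduces to $\partial_i$.

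\head{Normalized traces.}
The ring $R_\infty$ is the completed direct sum of the modules $R_mS^a$ with $a\in(\bZ[1/p]\cap[0,1))^d$.
Let $R^{(i)}$ be the subring given by the terms with $a_1=\dots=a_i=0$. Thus $R^{(0)}=R_\infty$ and $R^{(d)}=R_m$.
We have an orthogonal decomposition $R^{(i-1)}=R^{(i)}\oplus N^{(i)}$ into $\Gamma$-stable $R^{(i)}$-modules, where $N^{(i)}$ collects the terms with $a_i\neq0$.
For these terms, $\gamma_i$ multiplies $S^a$ by a root of unity of order at least $p^{m+1}$. Since $|\xi_m|<|\xi_{m+1}|$, it follows that
\begin{equation}\label{eq: tate}
\gamma_i-1\text{ is bijective on }N^{(i)}[1/p],\quad\text{and there }\ |(\gamma_i-1)x|\geq|\xi_{m+1}|\,|x|.
\end{equation}
We write $\tau_i:R^{(i-1)}\to R^{(i)}$ and $\tau:R_\infty\to R_m$ for the projections.

\head{Almost purity.}
Let $\wt U\to U_\infty$ be a pro-finite-\'etale Galois cover with group $\Delta_0$, and let $B=\wh\cO^+(\wt U)$. It is the unit ball for the spectral norm of $B[1/p]$.
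We have $B^{\Delta_0}=R_\infty$, and $H^i_{cont}(\Delta_0,B)$ is killed by $\fm$ for $i>0$ \cite[Lem. 4.10]{Sch}. This has two consequences, for any real number $\kappa>1$.
\begin{itemize}
\item[(A1)] If $x\in B[1/p]$ satisfies $|(\delta-1)x|\leq\eta$ for all $\delta\in\Delta_0$, then $|x-x_\infty|\leq\kappa\eta$ for some $x_\infty\in R_\infty[1/p]$.
\item[(A2)] A continuous cocycle $c:\Delta_0\to\GL_r(B)$ with $|c-1|\leq\eta<1/\kappa$ is trivialized by a matrix $g$ with $|g-1|\leq\kappa\eta$.
\end{itemize}
Indeed, (A1) restates the case $i=1$. In (A2), the map $c-1$ is an additive cocycle up to an error $\eta^2$, and $H^1(\Delta_0,B/a)$ is killed by $\fm$ for $0\neq a\in\cO_K$. So a change of basis within $\kappa\eta$ of $1$ replaces $\eta$ by $\kappa\eta^2$, and we iterate.

\head{The Sen operator.}
Every v-bundle $V$ carries a functorial Higgs field $\theta_V:V\to V\otimes\Omega^1_X$ \cite[Thm. 1.0.3]{RC}. In a chart, write $\theta_V=\sum_i\theta_i\dlog T_i$. If $V(U_\infty)$ is the base change of a $\Gamma$-stable finite projective $R_n[1/p]$-module, then on that module
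\[\theta_i=\lim_{N\to\infty}(\gamma_i^{p^N}-1)/p^N.\]
This formula fixes our sign. The characteristic polynomial of $\theta_V$ has coefficients $a_j\in H^0(X,\Sym^j\Omega^1_X)$.
We set $\|\theta_V\|=\max_j|a_j|^{1/j}$, for the norms defined by $\Sym^j\Omega^1_\fX$. In any chart, this is the largest absolute value of an eigenvalue of one of the $\theta_i$ over the fraction field of $R$.

\head{The $p$-adic Simpson correspondence.}
If $X$ is proper, Heuer constructs an equivalence between Higgs bundles and v-bundles by twisting with invertible modules over the spectral algebra \cite[Thm. 1.1, \S1.4]{Heu}. Pro-\'etale locally it identifies the Higgs field with the Sen operator, up to sign. We only need the following consequence.
\begin{itemize}
\item[(S)] If $X$ is proper, then the characteristic polynomial of any Higgs bundle on $X$ is that of $\theta_V$ for some v-bundle $V$.
\end{itemize}

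\subsection{Descent to level $m$}\label{sec: descent}

\begin{defn}\label{def: small}
A lattice $\cV$ is $\vp$-small if its domain is covered by charts $U$ such that $\cV|_{U_\infty}$ has a basis that is fixed by $\Gamma$ modulo $\vp$.

A $\vp$-module on a chart is a finite projective $R_m$-module $M$ with commuting semilinear automorphisms $\gamma_1,\dots,\gamma_d$ such that the operators $\nabla_i:=(\gamma_i-1)/\vp$ preserve $M$.
\end{defn}

The $\gamma_i$ are $R$-linear and congruent to $1$, so they define a continuous action of $\Gamma$ on $M$. Hence $M\otimes\wh\cO^+$ descends from $U_\infty$ to a $\vp$-small lattice $\cV(M)$ in a v-bundle on $U_K$.

\begin{lemma}\label{lem: bounded}
Let $M$ be a $\vp$-module. Then $M[1/p]$ is the set of $x\in M\otimes R_\infty[1/p]$ such that the sequence $(\nabla_i^jx)_{j\geq0}$ is bounded for every $i$.
\end{lemma}
\begin{proof}
We may assume that $M$ is free. The decomposition $M\otimes R_\infty=M\oplus\bigoplus_iM\otimes N^{(i)}$ is orthogonal and $\Gamma$-stable. The matrix of $\gamma_i$ is congruent to $1$ modulo $\vp$, so \eqref{eq: tate} gives $|\nabla_ix|\geq\epsilon^{-1}|x|$ on $M\otimes N^{(i)}$.
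\end{proof}

\begin{lemma}\label{lem: decomplete}
Let $c:\Gamma\to1+\vp M_r(R_\infty)$ be a continuous cocycle. There is a matrix $g\equiv1$ modulo $\fm$ such that $c'(\delta):=g^{-1}c(\delta)\delta(g)$ lies in $1+\vp M_r(R_m)$ for all $\delta\in\Gamma$. Moreover, $c'\equiv\tau(c)$ modulo $\vp\fm$.
\end{lemma}
\begin{proof}
By induction, it suffices to pass from $R^{(i-1)}$ to $R^{(i)}$. Write $\gamma=\gamma_i$. For $h\in M_r(N^{(i)})$, put $u(h)=(c(\gamma)-1)\gamma(1+h)$. By \eqref{eq: tate}, the map
\[h\longmapsto(\gamma-1)^{-1}\big(h\,\tau_i(u(h))-(1-\tau_i)u(h)\big)\]
is a contraction of $M_r(N^{(i)})$ with ratio $\epsilon$. Its fixed point $h$ satisfies $|h|\leq\epsilon$. With $g=1+h$, the fixed point equation says that $c'(\gamma)=1+\tau_i(u(h))$, which lies in $1+\vp M_r(R^{(i)})$.

For any $\delta\in\Gamma$, we have $c'(\gamma)\gamma(c'(\delta))=c'(\delta)\delta(c'(\gamma))$. So the $N^{(i)}$-component $x$ of $c'(\delta)$ satisfies $|(\gamma-1)x|\leq|\vp||x|$, and $x=0$ by \eqref{eq: tate}.
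Now apply $\tau_i$ to $gc'(\delta)=c(\delta)\delta(g)$. Since $\tau_i(g)=1$, we obtain
$c'(\delta)=1+\tau_i\big((c(\delta)-1)\delta(g)\big)$. This gives both congruences.
\end{proof}

To compare coordinates, let $f:U\to U'$ be a morphism between charts of two smooth formal schemes, with no condition on the coordinates. Primes denote objects attached to $U'$.
We take $\wt U=U_\infty\times_{U'_K}U'_\infty$. It is Galois over $U_K$ with group $\Delta=\Gamma\times\Gamma'$, and $\Delta_0=\Gamma'$.

\begin{prop}\label{prop: equiv}
On every chart $U$, the functor $M\mapsto\cV(M)$ is an equivalence from $\vp$-modules to $\vp$-small lattices. Pullbacks of $\vp$-small lattices are $\vp$-small.
\end{prop}
\begin{proof}
Lemma \ref{lem: bounded} recovers $M$ from the sections of $\cV(M)$ over $U_\infty$, so the functor is fully faithful. The remaining assertions are therefore local.
For both, it suffices to show that a lattice $\cV$ on $U$ comes from a $\vp$-module if it has a basis over $\wt U$ that is fixed by $\Delta$ modulo $\vp$.

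Choose $\vp'$ with $|\vp|<|\vp'|<|\xi_{m+1}|$. By (A2), there is a basis that is fixed by $\Delta_0$, and fixed by $\Delta$ modulo $\vp'$. It is a basis over $U_\infty$.
Lemma \ref{lem: decomplete} gives $\cV=\cV(M)$ for a free $\vp'$-module $M$. By Lemma \ref{lem: bounded}, the submodule $M\subset\cV(U_\infty)$ does not depend on $\vp'$. Hence $(\gamma_i-1)M\subset\bigcap_{\vp'}\vp'M=\vp M$.
\end{proof}

We now express the Sen operator in terms of the $\nabla_i$. Set $\Theta_i=p^m\vp^{-p^m}\theta_i$ and
\[P(x)=\frac{(1+\vp x)^{p^m}-1}{\vp^{p^m}}=\prod_{j=0}^{p^m-1}\Big(x-\frac{\zeta_m^j-1}{\vp}\Big),\qquad Q(y)=\frac{\exp(\vp^{p^m}y)-1}{\vp^{p^m}}.\]
The polynomial $P$ is monic with coefficients in $\cO_K$. Since $|\vp^{p^m}|<|p|^{1/(p-1)}$, the series $Q$ and its inverse under composition lie in $y+\fm\cO_K\langle y\rangle$.
On a $\vp$-module $M$ we have $\gamma_i^{p^m}=1+\vp^{p^m}P(\nabla_i)$. Taking logarithms, we find that $\Theta_i$ preserves $M$, and that
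\begin{equation}\label{eq: PQ}
\gamma_i^{p^m}=\exp(p^m\theta_i),\qquad\text{that is,}\qquad P(\nabla_i)=Q(\Theta_i).
\end{equation}

\subsection{The reduction functor}\label{sec: red}

In this subsection, $m\geq1$. A bar denotes reduction modulo $\fm$. On a $\vp$-module we have
$\nabla_i(fx)=\gamma_i(f)\nabla_ix+\vp^{-1}(\gamma_if-f)x$.
Hence $\overline\nabla=\sum_i\overline\nabla_i\dlog S_i$ is a flat $\lambda$-connection on $\overline M=M\otimes k$.

\begin{thm}\label{thm: red}
Let $\cV$ be a $\vp$-small lattice. The $\lambda$-connections $(\overline M,\overline\nabla)$ attached to $\cV$ on the various charts glue canonically to a flat $\lambda$-connection $\red_\vp\cV$ on $Y_m$.
The functor $\red_\vp$ commutes with tensor operations and with pullback. The operators $\Theta_i$ preserve $\cV$ and reduce to $\psi(\partial_i)^{p^{m-1}}$.
\end{thm}
\begin{proof}
The polynomial $P$ reduces to $(x^p-\lambda^{p-1}x)^{p^{m-1}}$, and $\partial_i^p=\partial_i$. So the last assertion follows from \eqref{eq: PQ}.
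On a tensor product, $\nabla_i$ acts by $\nabla_i\otimes1+1\otimes\nabla_i+\vp\nabla_i\otimes\nabla_i$, which gives the compatibility with tensor operations.

We treat gluing and pullback together. Let $f:U\to U'$ be as above. Let $M$ and $M'$ be $\vp$-modules with $\cV(M)=f^*\cV(M')$. We may assume that they have bases $e$ and $e'$. Then $e'=eg$ with $g\in\GL_r(B)$, and the cocycles of the two bases satisfy
\[c(\delta)\delta(g)=g\,c'(\delta)\qquad(\delta\in\Delta).\]
In particular, $\delta(g)\equiv g$ modulo $\vp$. Let $A_i$ and $A'_j$ be the matrices of $\nabla_i$ and $\nabla'_j$.
If $\delta$ maps to $\prod_i\gamma_i^{n_i}\in\Gamma$, then $c(\delta)\equiv1+\vp\sum_in_iA_i$ modulo $\vp^2$, and $(\delta-1)S_i/\xi_m\equiv n_iS_i$ modulo $\xi_m$. The same holds for $c'$. Therefore
\[\frac{(\delta-1)g}{\vp}+\sum_i\frac{A_ig}{S_i}\,\frac{(\delta-1)S_i}{\xi_m}-\sum_j\frac{gA'_j}{S'_j}\,\frac{(\delta-1)S'_j}{\xi_m}\equiv0\pmod\vp.\]
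By Lemma \ref{lem: differentials} below, $\bar g$ lies in $\GL_r(R_m\otimes k)$, and $R'_m\otimes k$ maps to $R_m\otimes k$. The latter map is the one induced by $f$, as one sees on $p^m$-th powers. The same lemma gives
\[\lambda\,\rd\bar g+\Big(\sum_i\overline A_i\dlog S_i\Big)\bar g=\bar g\Big(\sum_j\overline A{}'_j\dlog S'_j\Big).\]
So $\bar g$ is a horizontal isomorphism $f^*\overline M{}'\to\overline M$. It identifies both sides with the same submodule of $\cV(M)(\wt U)\otimes k$. Hence it is functorial and independent of the bases. The cocycle condition follows by using three towers at once.
\end{proof}

For $a\in\{\vp,\xi_m\}$, let $B^{[a]}$ be the ring of $x\in B$ that are fixed by $\Delta$ modulo $a$. We regard $R_m\otimes k$ as a subring of $B\otimes k$.

\begin{lemma}\label{lem: differentials}
The image of $B^{[\vp]}$ in $B\otimes k$ lies in $R_m\otimes k$. Suppose that $g,f_j\in B^{[\vp]}$ and $b_j\in B^{[\xi_m]}$ satisfy
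\[\frac{(\delta-1)g}{\vp}+\sum_jf_j\frac{(\delta-1)b_j}{\xi_m}\equiv0\pmod\vp\qquad\text{for all }\delta\in\Delta.\]
Then $\lambda\,\rd\bar g+\sum_j\bar f_j\,\rd\bar b_j=0$ in $\Omega^1_{Y_m}$.
\end{lemma}
\begin{proof}
Choose $\kappa>1$ with $\kappa^3\epsilon<1$. By (A1), we can write any $x\in B^{[a]}$ as $x=x^\infty+x^*$, with $x^\infty\in R_\infty$ and $|x^*|\leq\kappa|a|$.
Then $|(\delta-1)x^\infty|\leq\kappa|a|$ for all $\delta$. So \eqref{eq: tate} gives $|x^\infty-\tau x^\infty|\leq\kappa\epsilon$. Thus $x$ and $\tau x^\infty$ have the same reduction, which proves the first assertion.

Decompose $g,f_j,b_j$ in this way, and set $w=g^*/\vp+\sum_jf_j^\infty b_j^*/\xi_m$. Then $|w|\leq\kappa$.
In the hypothesis, replacing $f_j$ by $f_j^\infty$ costs at most $\kappa|\vp|$. Replacing $f_j^\infty(\delta-1)b_j^*/\xi_m$ by $(\delta-1)(f_j^\infty b_j^*)/\xi_m$ costs at most $\kappa^2|\vp|$. Hence
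\begin{equation}\label{eq: w}
\Big|\frac{(\delta-1)g^\infty}{\vp}+\sum_jf_j^\infty\frac{(\delta-1)b_j^\infty}{\xi_m}+(\delta-1)w\Big|\leq\kappa^2|\vp|.
\end{equation}
For $\delta\in\Delta_0$, only the last term is present. By (A1), we may therefore replace $w$ by some $w^\infty\in R_\infty[1/p]$ with $|w^\infty|\leq\kappa$, at the price of replacing the bound by $\kappa^3|\vp|<1$.
Next we replace $f_j^\infty$ by $\tau f_j^\infty$, which costs at most $\kappa^2\epsilon<1$.
Now take $\delta=\gamma_i$ in \eqref{eq: w} and apply $\tau$, which is $R_m$-linear and commutes with $\Gamma$. Since $|(\gamma_i-1)\tau w^\infty|\leq\kappa|\xi_m|<1$, we obtain
\[\frac{(\gamma_i-1)\tau g^\infty}{\vp}+\sum_j\tau f_j^\infty\,\frac{(\gamma_i-1)\tau b_j^\infty}{\xi_m}\equiv0\pmod\fm.\]
This says that $\lambda\partial_i\bar g+\sum_j\bar f_j\partial_i\bar b_j=0$, as desired.
\end{proof}

\subsection{Existence of small lattices}\label{sec: exist}

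\begin{prop}\label{prop: level m}
Let $U$ be a chart, and suppose that $\|\theta_V\|\leq\ell(\vp)$. There is a finitely generated $R_m$-submodule $L\subset V(U_\infty)$, stable under the $\nabla_i$, such that $L[1/p]$ is projective and $L\otimes R_\infty[1/p]=V(U_\infty)$.
\end{prop}
\begin{proof}
We first descend to some finite level. By approximation of idempotents, there are an integer $n_0$ and a finite projective $R_{n_0}[1/p]$-module $J$ such that $V(U_\infty)\oplus(J\otimes R_\infty)$ is free. Let $p^{n_0}\Gamma$ act on the second summand through $R_\infty$.
For $n\gg0$, a given basis is fixed by $p^{n-1}\Gamma$ modulo $\xi_1$. Apply Lemma \ref{lem: decomplete} to the chart $\Spf R_{n-1}$, with $\xi_1$ in place of $\vp$.
The description of the result in Lemma \ref{lem: bounded} respects the direct sum, and on the first summand it is stable under $\Gamma$.
We obtain a $\Gamma$-stable finite projective $R_n[1/p]$-module $V_n$ whose base change is $V(U_\infty)$. By \eqref{eq: PQ}, we have $\gamma_i^{p^n}=\exp(p^n\theta_i)$ on $V_n$. We may assume that $n\geq m$.

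By hypothesis, the characteristic polynomial of $\Theta_i$ lies in $R[t]$. Hence $R[\Theta_i]$ is a finite $R$-algebra, in which every series of $\cO_K\langle y\rangle$ can be evaluated at $\Theta_i$. In particular, we can form
\[\sigma_i=\gamma_i^{p^m}\exp(-p^m\theta_i).\]
These semilinear automorphisms of $V_n$ commute with each other, with $\Gamma$ and with the $\theta_j$. They satisfy $\sigma_i^{p^{n-m}}=1$.
So they form a descent datum for the finite \'etale Galois extension $R_m[1/p]\to R_n[1/p]$. Let $V_m\subset V_n$ be the module of invariants.

On $V_m$ we have $P(\nabla_i)=Q(\Theta_i)\in R[\Theta_i]$. Since $P$ is monic, the commuting $R$-linear operators $\nabla_i$ generate a finite $R$-algebra $R[\nabla]$.
Choose a finitely generated $R_m$-submodule $L_0$ with $L_0[1/p]=V_m$. By the Leibniz rule, $L=R_m\cdot R[\nabla]L_0$ has the required properties.
\end{proof}

\begin{thm}\label{thm: exist}
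The following conditions on a v-bundle $V$ are equivalent:
\begin{enumerate}
\item $\|\theta_V\|\leq\ell(\vp)$;
\item $V$ has a $\vp$-small lattice on some nonempty open subset of $\fX$;
\item $V$ has a $\vp$-small lattice on a big open subset of $\fX$.
\end{enumerate}
Every lattice as in (2) extends to a big open subset. An inclusion between two $\vp$-small lattices that holds on a nonempty open subset holds wherever both are defined.
\end{thm}
\begin{proof}
Condition (2) implies (1) because the $\Theta_i$ preserve the lattice. Condition (1) implies (2) because the module $L$ of Proposition \ref{prop: level m} is locally free on a nonempty open subset.
The last assertion follows from Lemma \ref{lem: bounded}, since the norm on a $\vp$-module is unchanged when the chart shrinks.

It remains to extend a lattice as in (2). By the last assertion, we may work on one chart $U$. Let $L$ be as in Proposition \ref{prop: level m}.
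On a small enough $U_0=\Spf R\langle1/f\rangle$, the module $L$ is free and the given lattice comes from a free $\vp$-module $M_0$. By Lemma \ref{lem: bounded}, $M_0[1/p]$ is the restriction of $L[1/p]$. Set $M=L[1/p]\cap M_0$, which is stable under the $\nabla_i$.

By approximating and multiplying by a power of $f$, we find a basis of $M_0^\vee$ inside $L[1/p]^\vee$. Adding small multiples of generators of $L[1/p]^\vee$, we obtain a finitely generated $R_m$-module $N$ that generates both $M_0^\vee$ and $L[1/p]^\vee$.
Since $R_m=R_m[1/p]\cap R_m\langle1/f\rangle$, we have $M=\Hom_{R_m}(N,R_m)$. So $M$ is finitely presented, and it restricts to $M_0$.
By the definition of $M$, the map $\overline M\to\overline M_0$ is injective. Thus $\overline M$ is torsion free on a smooth variety. It is therefore locally free on a big open subset of $U$, and so is $M$.
\end{proof}

\section{Semistable reduction theorem}
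In \S\ref{sec: degree}, we define degree and semistability.
In \S\ref{sec: algebra}, we deform the sheaf of $\lambda$-differential operators to $\cO_K$.
We use this deformation to prove Theorem \ref{intro: ss} in \S\ref{sec: langton} and \S\ref{sec: surj}.
In \S\ref{sec: consequences}, we vary $\vp$ and give the application to characteristic $p$.
Throughout this section, $m\geq1$.

\subsection{Degree and semistability}\label{sec: degree}

Until the end of \S\ref{sec: surj}, $\fX$ is the completion of a smooth projective $\cO_K$-scheme with an ample line bundle $H$.
For a sheaf on a big open subset of $Y_m$, its \emph{normalized degree} is $p^{-md}$ times its degree with respect to the pullback of $H$. It is invariant under pullback along $Y_{m+1}\to Y_m$.

We define $\deg V$ to be the normalized degree of $\red_\vp\cV$, for any $\vp$ and any $\vp$-small lattice $\cV$ on a big open subset. To see that this is well defined, take determinants.
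In rank one, two $\vp$-small lattices are proportional, because $R_m[1/p]^\times=K^\times R_m^\times$. Enlarging $|\vp|$ replaces $M$ by $M\otimes R_{m'}$ with $m'\geq m$, so it pulls back the underlying bundle of the reduction.
The same definition applies to v-bundles on the generic fiber of a big open subset. We write $\mu$ for the slope.

\begin{defn}\label{def: ss}
A v-bundle $V$ is semistable if $\mu(W)\leq\mu(V)$ for every nonzero subbundle $W$ of $V$ defined on the generic fiber of a big open subset of $\fX$.
\end{defn}

A continuous representation $\rho:\pi_1(X)\to\GL_r(K)$ defines a v-bundle $V_\rho$, and this functor is fully faithful \cite[Thm. 5.2]{HeuL}.

\begin{lemma}\label{lem: reps}
The v-bundle $V_\rho$ is semistable of degree $0$. On a curve, the degree of every v-bundle is an integer.
\end{lemma}
\begin{proof}
A continuous character $\chi$ has a power $\chi^N$ that is trivial modulo $p^2$. By (A2) and Lemma \ref{lem: decomplete}, the lattice $\chi^N\otimes\wh\cO^+$ comes from $\xi_1$-modules whose bases are congruent to the constant basis modulo $\fm$. Its reduction is therefore a trivial line bundle. So $\deg V_\chi=0$, and hence $\deg V_\rho=0$.

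Let $X$ be a curve. The quotient of the group of v-line bundles by $\Pic(X)$ is $H^0(X,\Omega^1_X)$ \cite[Thm. 1.3]{HeuL}. Characters map onto this quotient, through the logarithm and the Hodge-Tate map. Hence every v-line bundle has the form $L\otimes V_\chi$ with $L\in\Pic(X)$.
An extension of $L$ to $\fX$ gives a $\vp$-small lattice, which shows that our degree of $L$ is the usual one. This proves the second assertion.

Let $W\subset V_\rho$ have rank $s$, and write $\det W=L\otimes V_\chi$. Then $L$ is a subbundle of $V_{\rho'}$, where $\rho'=\wedge^s\rho\otimes\chi^{-1}$.
If $\deg L>0$, then some power of $L$ has a nonzero section with a zero. But nonzero sections of a tensor power of $V_{\rho'}$ are invariant vectors, and they vanish nowhere. So $\deg W\leq0$.

In higher dimension, choose a big open subset on which $W$ has a $\vp$-small lattice. For $n\gg0$, it contains a smooth curve cut out in $X_k$ by $d-1$ sections of $H^n$. Lifting these sections gives a smooth projective curve over $\cO_K$ in the same open subset.
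By Theorem \ref{thm: red}, the restriction of $W$ to this curve has degree $n^{d-1}\deg W$. We conclude by the case of curves.
\end{proof}

\subsection{Algebras of difference operators}\label{sec: algebra}

Let $U$ be a chart. The ring of functions on its formal cotangent bundle is $Z=R\langle y_1,\dots,y_d\rangle$, with tautological form $\sum_iy_i\dlog T_i$.
Let $D$ be the $Z$-algebra generated by $R_m\langle y\rangle$ and commuting elements $\nabla_1,\dots,\nabla_d$, subject to
\[\nabla_if=\gamma_i(f)\nabla_i+\frac{\gamma_if-f}{\vp}\quad(f\in R_m),\qquad P(\nabla_i)=Q(y_i).\]
The first relation already makes $P(\nabla_i)$ central, because $\gamma_i^{p^m}$ fixes $R_m$. So $D$ is free of rank $p^{md}$ over $R_m\langle y\rangle$.
The algebra $D\otimes k$ is the ring of $\lambda$-differential operators on $Y_m$ over $U$.
By \eqref{eq: PQ}, a $\vp$-module is the same as a $D$-module that is finite projective over $R_m$, with $y_i$ acting by $\Theta_i$.

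\begin{prop}\label{prop: algebra}
Let $D$ and $D'$ come from two systems of coordinates on $U$. There is an isomorphism of $Z$-algebras $\alpha:D'\to D$ that reduces to the identity of the ring of $\lambda$-differential operators and has the following property.
For each $\vp$-small lattice on $U$, with $\vp$-modules $M$ and $M'$, there is an $\alpha$-semilinear isomorphism $M'\to M$. It is natural in the lattice, and it reduces to the isomorphism of Theorem \ref{thm: red}.
\end{prop}
\begin{proof}
The estimate \eqref{eq: tate} and the statements (A1) and (A2) remain valid if we adjoin the $\Delta$-invariant variables $y$ to all rings and use Gauss norms. So do the proofs of Proposition \ref{prop: equiv} and of the gluing in Theorem \ref{thm: red}.

Apply them to the free $R'_m\langle y\rangle$-module $D'$, on which $\gamma'_j$ acts by left multiplication by $1+\vp\nabla'_j$. We obtain a free $R_m\langle y\rangle$-module $N$ with operators $\nabla_i$, and a $\Delta$-equivariant equality
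\begin{equation}\label{eq: bimodule}
B\langle y\rangle\otimes_{R_m\langle y\rangle}N=B\langle y\rangle\otimes_{R'_m\langle y\rangle}D'.
\end{equation}
By Lemma \ref{lem: bounded}, $N$ is stable under right multiplication by $D'$.
The normalized Sen operator of $D'$ is the tautological form. The Sen operator does not depend on coordinates, so the same is true for $N$ after specializing $y$ to any point of $\cO_K^d$. It is therefore true for $N$ itself. Thus $N$ is a $(D,D')$-bimodule.

The gluing isomorphism identifies the bimodule $N\otimes k$ with $D'\otimes k=D\otimes k$. Choose $\nu\in N$ lifting $1$. By Nakayama's lemma, $N$ is the free left $D$-module on $\nu$. Define $\alpha$ by $\nu x=\alpha(x)\nu$. It is an isomorphism, because it is one modulo $\fm$.

Let $M'$ be a $\vp$-module for $D'$, and put $M=N\otimes_{D'}M'=\nu\otimes M'$. It is finite over $R$, it has no $p$-torsion, and $\overline M=\overline M{}'$. So it is a $\vp$-module for $D$.
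Each $y_i$ satisfies a monic polynomial over $R$ on $M$ and on $M'$. Tensoring \eqref{eq: bimodule} with $M'$ over $D'$ therefore gives $B\otimes_{R_m}M=B\otimes_{R'_m}M'$. Hence $\cV(M)=\cV(M')$, and $x\mapsto\nu\otimes x$ is the desired isomorphism.
\end{proof}

\subsection{Semistable reduction}\label{sec: langton}

For $\lambda$-connections on big open subsets of $Y_m$, semistability means slope semistability with respect to $\nabla$-stable subsheaves. We identify objects that agree on a big open subset. The semistable objects of a given slope then form an abelian category, in which every object has finite length and exactness can be checked at the generic point.

\begin{thm}\label{thm: ss}
Suppose that $\|\theta_V\|\leq\ell(\vp)$.
\begin{enumerate}
\item $V$ is semistable if and only if it has a $\vp$-small lattice $\cV$ on a big open subset such that $\red_\vp\cV$ is semistable.
\item Any two semistable reductions $\red_\vp\cV$ and $\red_\vp\cV'$ of $V$ have the same Jordan-H\"older factors.
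\end{enumerate}
\end{thm}
\begin{proof}
Let us first prove (1). Suppose that $\red_\vp\cV$ is semistable, and let $W\subset V$ be a subbundle. Since $\|\theta_W\|\leq\|\theta_V\|$, it has a $\vp$-module $M_W$ on some chart, and $M_W[1/p]\subset M[1/p]$.
The quotient of $M$ by $M\cap M_W[1/p]$ has no $p$-torsion, so it is free after shrinking the chart. Thus $M\cap M_W[1/p]$ is a $\vp$-module and a direct summand of $M$.
By Theorem \ref{thm: exist}, it extends to a lattice of $W$ contained in $\cV$ on a big open subset. The reduction of this lattice injects into $\red_\vp\cV$. Hence $\mu(W)\leq\mu(V)$.

Conversely, let $V$ be semistable. Choose $\cV$ by Theorem \ref{thm: exist}, and suppose that its reduction $E$ is not semistable. Let $F\subset E$ be the maximal destabilizing subobject, and put $G=E/F$. After passing to a smaller big open subset, both are locally free.
Lemma \ref{lem: modification} below gives a new lattice whose reduction $E'$ is a non-split extension
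\begin{equation}\label{eq: ext}
0\to G\to E'\to F\to0.
\end{equation}
Every nonzero subobject of $G$ has slope smaller than $\mu(F)$. So a subobject of $E'$ has slope at most $\mu(F)$, and equality forces it to inject into $F$. If it also had the rank of $F$, it would split \eqref{eq: ext} on a big open subset, and hence everywhere.
Thus the pair formed by the slope and the rank of the maximal destabilizing subobject has decreased in the lexicographic order. These slopes are bounded below by $\mu(V)$ and have bounded denominators. So we reach a semistable reduction after finitely many steps.

We now prove (2). The local ring of $\Spf R_m$ at the generic point is a valuation ring with value group $|K^\times|$. So on a small chart, the $\vp$-modules $M$ and $M'$ of $\cV$ and $\cV'$ have bases $(e_j)$ and $(t_je_j)$ with $t_j\in K^\times$.
For $t\in K^\times$, let $\cN_t$ be the extension of the $\vp$-module $M\cap tM'$ to a big open subset. The map
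\[\red_\vp\cN_t\to\red_\vp\cV\oplus\red_\vp(t\cV')\]
is injective, and both sides have slope $\mu(V)$. So $\red_\vp\cN_t$ is semistable.

Suppose that $|t|<|t'|$, and that no $|t_j|^{-1}$ lies strictly between them. The elementary divisors of $\cN_t\subset\cN_{t'}$ are then $1$ and $t/t'$.
This inclusion and multiplication by $t/t'$ induce a two-periodic complex with terms $\red_\vp\cN_t$ and $\red_\vp\cN_{t'}$, which is exact at the generic point. Hence these two objects have the same Jordan-H\"older factors.
Finally, $\cN_t=\cV$ for $|t|$ large, and $\cN_t=t\cV'$ for $|t|$ small.
\end{proof}

\begin{lemma}\label{lem: modification}
Let $V$, $\cV$, $F$ and $G$ be as in the proof above, with $V$ semistable. Then $V$ has a $\vp$-small lattice whose reduction is a non-split extension \eqref{eq: ext}.
\end{lemma}
\begin{proof}
Cover the domain of $\cV$ by finitely many charts, with algebras $D_i$ and $\vp$-modules $M_i$. On the overlaps, fix isomorphisms $\varphi_{ij}:M_j\to M_i$ as in Proposition \ref{prop: algebra}. By their naturality, a family of $\vp$-submodules of the $M_i$ that is respected by the $\varphi_{ij}$ glues to a subsheaf of $\cV$.

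For $0\neq a\in\fm$, a \emph{lift of $F$ modulo $a$} is a family of $D_i$-submodules of the $M_i/a$ with locally free quotients, respected by the $\varphi_{ij}$ and reducing to $F$.

\smallskip\noindent\textbf{Claim.} Lifts are unique. For each $n\geq1$ there is a divisor $a_n\in\fm$ of $p^n$ with the following property: if $b\in\fm$ divides $p^n$, then $F$ lifts modulo $b$ if and only if $b$ divides $a_n$.
\smallskip

The ring $\cO_K/p^n$ is the filtered union of its Artinian local $W(k)$-subalgebras. Modulo $p^n$, our data consist of finitely many finitely presented algebras, modules and isomorphisms. So they descend to flat data over one such subalgebra $\Lambda$.
Consider the functor of flat lifts of $F$ on Artinian local $\Lambda$-algebras with residue field $k$. Like any Quot functor, it satisfies Schlessinger's criterion for pro-representability. Its tangent space is the space of horizontal maps $F\to G$, which is zero. Hence it is represented by a quotient $\Lambda/I$.
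Every lift modulo $b$ is defined over an Artinian $\Lambda$-subalgebra of $\cO_K/b$. Since $I$ is finitely generated, the preimage of $I\cdot\cO_K/p^n$ in $\cO_K$ is a principal ideal $(a_n)$. The Claim follows.

If $F$ lifted modulo every $p^n$, then the limit of the lifts would define a subbundle of $V$ with slope $\mu(F)>\mu(V)$. So there is $0\neq a\in\fm$ such that $F$ lifts modulo $a$, but not modulo any $b$ with $|b|<|a|$.
Let $M'_i\subset M_i$ be the preimage of the lift modulo $a$. Locally, $M_i=M^1\oplus M^2$ and $M'_i=M^1\oplus aM^2$. So the $M'_i$ are $\vp$-modules, and they glue to a lattice $\cV'$.
Multiplication by $a$ and the inclusion $\cV'\subset\cV$ induce the sequence \eqref{eq: ext} for $E'=\red_\vp\cV'$.

Suppose that $G$ has a $\nabla$-stable complement $F'$ in $E'$. Descend the data for $\cV'$ modulo $p$ to an Artinian subalgebra as above. This subalgebra maps to $\cO_K/a'$ through $k$ for some $0\neq a'\in\fm$, so $F'$ lifts modulo $a'$. Let $M''_i\subset M'_i$ be the preimage of that lift.
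Locally, choose a direct summand $M^3\subset M'_i$ that reduces to the lift. Its image in $\overline M_i$ is $F$. Therefore
\[M_i=M^3\oplus M^2,\qquad M'_i=M^3\oplus aM^2,\qquad M''_i=M^3\oplus aa'M^2.\]
So the $M''_i$ define a lift of $F$ modulo $aa'$, which is a contradiction.
\end{proof}

\subsection{Surjectivity on curves}\label{sec: surj}

\begin{thm}\label{thm: surj}
Let $X$ be a curve of genus $g\geq2$. Every $\lambda$-connection on $Y_m$ whose usual degree is divisible by $p^m$ is the reduction of a $\vp$-small lattice on $\fX$.
In particular, reduction maps the semistable v-bundles of rank $r$ and degree $e$ with $\|\theta_V\|\leq\ell(\vp)$ onto the $k$-points of the moduli space of semistable $\lambda$-connections on $Y_m$ of rank $r$ and degree $p^me$.
\end{thm}
\begin{proof}
The second assertion follows from the first and Theorem \ref{thm: ss}.
Cover $\fX$ by two charts, and glue their algebras by Proposition \ref{prop: algebra}. We obtain a sheaf of algebras $\cD$ on $\fX$, whose center contains the functions on the cotangent bundle.
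The $\vp$-small lattices of rank $r$ are the $\cD$-modules that are locally free of rank $rp^m$ over $\cO_\fX$, and $\red_\vp$ is reduction modulo $\fm$.

\smallskip\noindent$\bullet$ \underline{Step 1: the reductions form a closed set.}
Modulo each $p^n$, the stack of such $\cD$-modules is affine and of finite presentation over the stack of vector bundles on $\fX/p^n$. So the resulting formal stack has smooth charts $\Spf A$, with $A$ topologically of finite type over $\cO_K$. Its special fiber is the stack of $\lambda$-connections of rank $r$ on $Y_m$.
A $k$-point of $\Spf A$ lifts to $\cO_K$ exactly when it lies in the closed subset defined by the $p$-power torsion of $A$ \cite[\S3]{BL}.

\smallskip\noindent$\bullet$ \underline{Step 2: smooth spectral curves are dense.}
Put $j=m-1$ if $\lambda\neq0$, and $j=m$ if $\lambda=0$. A $\lambda$-connection has a spectral curve $\Sigma'\subset T^*Y_j$, defined by its $p$-curvature or by its Higgs field respectively. We claim that those with $\Sigma'$ smooth are dense.
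The de Rham and Higgs stacks are isomorphic \'etale locally on the Hitchin base \cite[Thm. 3.29]{Gro}, so we may consider Higgs bundles.

The nilpotent cone has dimension $r^2(g-1)$, by Laumon's argument \cite{Lau}, which works in every characteristic. Indeed, where the filtration by the kernels of the powers of the Higgs field has fixed type, deformations are governed by a complex $\mathfrak p\to\mathfrak n\otimes\omega$. Here $\mathfrak p$ consists of the endomorphisms that preserve the filtration, and $\mathfrak n$ is its nilradical. The differential is generically surjective, and the Euler characteristic is $r^2(1-g)$.
By scaling, all Hitchin fibers have dimension at most $r^2(g-1)$. The base has dimension $r^2(g-1)+1$, and each component of the Higgs stack has dimension at least $2r^2(g-1)+1$. So each component dominates the base. Since the general spectral curve is smooth, the claim follows.

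\smallskip\noindent$\bullet$ \underline{Step 3: the case of a smooth spectral curve $\Sigma'$.}
The $j$-th Frobenius twist of $\Sigma'$ is a smooth connected spectral curve $\Sigma_k\subset T^*X_k$. Lift it to a spectral curve $\Sigma$ over $\cO_K$.
By (S), there is a v-bundle whose normalized Sen operator has spectral curve $\Sigma$. By Theorem \ref{thm: exist}, it has a $\vp$-small lattice, which we view as a $\cD$-module $M$.
By Cayley-Hamilton, $M$ is an $\cO_\Sigma$-module. Its reduction has spectral curve $\Sigma'$ by Theorem \ref{thm: red}, and degree divisible by $p^m$ by Lemma \ref{lem: reps}.

The $\lambda$-connections with spectral curve $\Sigma'$ form a torsor under $\Pic(\Sigma')$ \cite{Gro}. Twisting by a line bundle of degree $e'$ changes the degree by $p^{m-j}e'$.
So each one of degree divisible by $p^m$ is the twist of $\overline M$ by a line bundle of degree divisible by $p^j$.
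Such a line bundle is a pullback along the relative Frobenius $\Sigma'\to\Sigma_k$, because this pullback is an isogeny on Jacobians. The line bundle on $\Sigma_k$ lifts to a line bundle $\mathcal L$ on $\Sigma$. Then $M\otimes_{\cO_\Sigma}\mathcal L$ has the required reduction.

Since the degree is locally constant, the three steps prove the theorem.
\end{proof}

\subsection{Consequences in positive characteristic}\label{sec: consequences}

We first compare the reductions at neighbouring radii.

\begin{prop}\label{prop: flow}
Let $\cV$ be a $\vp$-small lattice in $V$, and let $\Fil$ be a finite decreasing filtration of $E=\red_\vp\cV$ by subbundles.
\begin{enumerate}
\item Suppose that $\nabla\Fil^s\subset\Fil^{s-1}\otimes\Omega^1$. If $|\vp'|$ is slightly larger than $|\vp|$, then $V$ has a $\vp'$-small lattice with reduction $(\Gr E,\Gr\nabla)$.
\item Suppose that $\vp=\xi_m$ with $m\geq2$, that $\Fil$ is horizontal, and that $\Gr E$ has zero $p$-curvature. If $|\vp'|$ is slightly smaller than $|\vp|$, then $V$ has a $\vp'$-small lattice whose reduction is the Cartier descent of $\Gr E$ to $Y_{m-1}$, with Higgs field $-\Gr\psi$.
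\end{enumerate}
\end{prop}
\begin{proof}
On finitely many charts, choose bases of the $\vp$-modules whose reductions are adapted to $\Fil$. In case (2), choose them to be horizontal in $\Gr E$.
Take $t\in\fm$ with $|t|$ close to $1$, and multiply the basis vectors of degree $s$ by $t^{-s}$. This multiplies by $t^n$ each matrix block that raises the degree by $n$.
The blocks of the transition matrices with $n<0$ vanish modulo $\fm$. So the new lattices glue, and their transition matrices reduce to those of $\Gr E$.

In case (1), put $\vp'=\vp/t$. The blocks of $\nabla_i$ with $n<-1$ vanish modulo $\fm$. So the new matrix of $(\gamma_i-1)/\vp'=t\nabla_i$ is integral, and it reduces to $\Gr\nabla_i$.

In case (2), put $\vp'=t\vp$. The blocks of $\nabla_i$ with $n\leq0$ vanish modulo $\fm$. So the new matrix of $\gamma_i$ is congruent to $1+\vp'A_i$ modulo $\vp'\fm$, where $A_i$ is the block with $n=1$.
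By Lemma \ref{lem: decomplete} at level $m-1$, the Higgs field of the reduction is given by the projections of the $\overline A_i$ to $R_{m-1}\otimes k$. The form $\sum_i\overline A_i\dlog S_i$ is closed, so these projections equal $\overline A_i-\partial_i^{p-1}\overline A_i=-\Gr\psi(\partial_i)$.
\end{proof}

Recall that the crystalline differential operators of $Y_1$ form an Azumaya algebra $\mathcal A$ of degree $p^d$ on $T^*X_k$. It need not split on subvarieties that are finite over $X_k$ \cite{Zha}.

\begin{thm}\label{thm: char p}
Let $\fX$ be smooth and proper over $\cO_K$. Let $(E,\phi)$ be a Higgs bundle of rank $r$ on $X$ whose characteristic polynomial has coefficients $a_j\in H^0(\fX,\Sym^j\Omega^1_\fX)$.
\begin{enumerate}
\item There is a reflexive sheaf of rank $r$ on $Y_1$ with a flat connection whose de Rham-Hitchin image is $(\bar a_j)$.
\item If $Z\subset T^*X_k$ is a component of multiplicity $n$ of the spectral cycle of $(\bar a_j)$, then the index of $\mathcal A$ over $k(Z)$ divides $n$. In particular, $\mathcal A$ splits over $k(Z)$ if $p\nmid n$.
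\end{enumerate}
\end{thm}
\begin{proof}
Take $\vp=\xi_1$, so that $m=1$ and $\lambda=1$. Apply (S) to $(E,\vp^pp^{-1}\phi)$. We obtain a v-bundle $V$ whose normalized Sen operator has characteristic polynomial $(a_j)$. In particular, $\|\theta_V\|\leq\ell(\vp)$.
Theorems \ref{thm: exist} and \ref{thm: red} give a flat connection on a big open subset of $Y_1$, with de Rham-Hitchin image $(\bar a_j)$. Its direct image to $Y_1$ is coherent and reflexive, and it inherits the connection. This proves (1).

The corresponding $\mathcal A$-module has length $p^dn$ over the local ring of $T^*X_k$ at the generic point of $Z$. The simple module over $\mathcal A\otimes k(Z)$ has dimension $p^d$ times the index, and the index divides $p^d$. This proves (2).
\end{proof}

\end{document}
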